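# A sharp global energy inequality and the stability of all finite-energy monotone galaxy models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q=F(e,\ell)$ be a spherical steady state of the gravitational Vlasov–Poisson system, with $F$ nonincreasing in the particle energy $e$. We assume only that the potential energy of $Q$ is finite. We prove an explicit lower bound, with an optimal universal constant, for the energy excess of every spherical rearrangement of $Q$ at fixed angular momentum. Hence $Q$ is the unique *global* minimizer of the energy in this class, and it is nonlinearly stable under spherical perturbations, with a rate. For isotropic $Q$, global minimality and orbital stability hold without symmetry. No continuity, strict monotonicity, boundedness, compact support or finite mass is required. The results apply to the Hernquist, Jaffe and Navarro–Frenk–White models.

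## 1. Introduction

We consider
$$
\partial_tf+v\cdot\nabla_xf-\nabla\phi_f\cdot\nabla_vf=0,\qquad \rho_f=\int f\,dv,\qquad \phi_f=-\frac1{|x|}*\rho_f
$$
on $\mathbb R^3\times\mathbb R^3$. The kernel $1/(4\pi|x|)$ used in [LMR1, LMR2] corresponds to multiplying $f$ by a constant. The energy is $H=K-W$, where
$$
K(f)=\frac12\int|v|^2f,\qquad W(f)=\frac12\iint\frac{\rho_f(x)\rho_f(y)}{|x-y|}\,dx\,dy=\frac1{8\pi}\|\nabla\phi_f\|_2^2 .
$$
$W$ is a positive definite quadratic form of the density. We also write $W(\rho)$, and $W(\cdot,\cdot)$ for the associated bilinear form. Given $Q$, put
$$
\phi=\phi_Q,\qquad e=\tfrac12|v|^2+\phi(x),\qquad \ell=|x\times v|^2 .
$$

### 1.1. Previous results

The linear stability of steady states $Q=F(e,\ell)$ with $\partial_eF<0$ goes back to Antonov [An] and to Doremus, Baumann and Feix [DBF]. Nonlinear stability was first proved for special families, such as polytropes and the Plummer sphere, by energy–Casimir methods; see [Wo, GR] and the survey [Mo]. The minimization of $H$ among all rearrangements of a given function was studied in the physics literature in [WZS, Al].

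The strongest general results we know assume:

**(R)** $Q$ and $F$ are continuous, $Q$ has compact support, $F=0$ for $e\ge e_0$ with some $e_0<0$, and $F$ is $C^1$ with $\partial_eF<0$ where it is positive.

Under (R) the following is known.

* Lemou, Méhats and Raphaël [LMR1] proved that $Q$ is a *local* minimizer of $H$ among spherical functions equimeasurable with $Q$ at fixed $\ell$. Their coercivity constant and neighbourhood come from compactness arguments. They deduced stability under spherical perturbations that are bounded in $L^\infty$.
* For $F=F(e)$, the same authors [LMR2] proved local minimality and orbital stability under perturbations without symmetry.
* For $F=F(e)$, Lemou [Le] made this quantitative when $\phi_f$ is close to a translate of $\phi_Q$. Iacobelli [Ia] deduced a local uniqueness theorem for steady states, under further assumptions.

We replace local minimality by a sharp global inequality, and we replace (R) by monotonicity and finite energy.

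### 1.2. Definitions

A function is *spherical* if it depends only on $r=|x|$, $p=x\cdot v/r$ and $\ell$. In these variables $dx\,dv=4\pi^2\,dr\,dp\,d\ell$ and $|v|^2=p^2+\ell/r^2$.

**Definition.** A *monotone equilibrium* is a spherical $Q\ge0$ with $0<W(Q)<\infty$ such that $Q=F(e,\ell)$ a.e., where $F:\mathbb R\times(0,\infty)\to[0,\infty]$ is Borel and nonincreasing in $e$. It is *isotropic* if $F=F(e)$. Its mass $M=\int Q$ may be infinite.

We treat two settings together.

* **Setting (S).** $Q$ is any monotone equilibrium, and all functions are spherical. A *fibre* is a level set of $\ell$, with the measure $d\nu=4\pi^2dr\,dp$. We put $\bar\rho_f=\rho_f$.
* **Setting (I).** $Q$ is an isotropic monotone equilibrium, and other functions need no symmetry. The only fibre is $\mathbb R^6$, with Lebesgue measure $\nu$, and the argument $\ell$ is dropped. We put $\bar\rho_f=\rho_f^*$, the symmetric decreasing rearrangement of $\rho_f$.

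For $f\ge0$ let $\mu_f(\tau,\ell)=\nu\{f>\tau\}$, computed on the fibre $\ell$. Write
$$
f\preceq g\quad\text{if}\quad\mu_f\le\mu_g\ \text{ a.e.}
$$
This includes the case where $f$ and $g$ are equimeasurable. The enclosed mass and the Lagrangian radii of $f$ are
$$
m_f(r)=\int_{|x|<r}\bar\rho_f,\qquad r_f(m)=\inf\{r:m_f(r)>m\},\qquad \inf\emptyset=\infty .
$$

### 1.3. The variational results

**Theorem 1.** *In either setting, $W(Q)=2K(Q)$. If $f\preceq Q$ and $K(f)<\infty$, then*
$$
W(f)\le W(\bar\rho_f)\le2\sqrt{K(f)K(Q)} \tag{1}
$$
*and*
$$
\boxed{\;H(f)-H(Q)\ \ge\ \frac12\int_0^M m\,r_Q(m)\Big(\frac1{r_f(m)}-\frac1{r_Q(m)}\Big)^2dm\ +\ \big[W(\bar\rho_f)-W(f)\big].\;} \tag{2}
$$
*Equality holds in (1) and (2) for all dilations $Q(\gamma x,v/\gamma)$, $\gamma>0$. Thus the constants are optimal for every $Q$.*

The bracket in (2) vanishes in (S). It is nonnegative in (I) by Riesz's rearrangement inequality.

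**Corollary 2.** *Let $f\preceq Q$, $K(f)<\infty$ and $\Delta=H(f)-H(Q)$.*

(a) *We have $\Delta\ge0$. Equality holds only for $f=Q$ in (S), and only for the spatial translates of $Q$ in (I). In either setting, a monotone equilibrium is determined by $\mu_Q$.*

(b) *We have $W(\bar\rho_f-\rho_Q)\le2\sqrt{K(Q)\Delta}$. If $m_Q(r)/r^\kappa$ is nonincreasing for some $\kappa>0$, then $W(\bar\rho_f-\rho_Q)\le(2\kappa+1)\Delta$.*

(c) *In (S), if $Q$ is isotropic, then*
$$
W(f-Q)\le7\Delta,\qquad K(|f-Q|)\le20\sqrt{K(Q)\Delta}+\Delta .
$$

### 1.4. The stability results

Let $f^\sharp(V,\ell)=|\{\tau>0:\mu_f(\tau,\ell)>V\}|$, for $V>0$, be the decreasing rearrangement of $f$ on each fibre. Put
$$
\delta(f)=\|(f^\sharp-Q^\sharp)_+\|_{9/7},\qquad \|u\|_Q=\int\big(\tfrac12|v|^2+|\phi|\big)|u|,\qquad f^z(x,v)=f(x+z,v).
$$
By Lemma 8 below, $W(f)$ is finite whenever $K(f)$ and $\delta(f)$ are.

Call a solution with datum $f_0$ *admissible* if $K(f(t))<\infty$, $f(t)\preceq f_0$ and $H(f(t))\le H(f_0)$ for all $t\geq 0$. The global classical solutions with data $0\le f_0\in C^1_c$ [Pf, LP] are admissible. Indeed, they conserve $H$, and their characteristic flow preserves volume and, for spherical data, $\ell$. The renormalized solutions used in [LMR2] are admissible in (I).

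**Theorem 3.** *In either setting, for every $\varepsilon>0$ there is $\eta_0>0$ with the following property. If $f\ge0$, $K(f)<\infty$, $\delta(f)\le\eta_0$ and $H(f)\le H(Q)+\eta_0$, then*
$$
\|f^z-Q\|_Q+W(f^z-Q)\le\varepsilon
$$
*for some $z\in\mathbb R^3$, with $z=0$ in (S). If $M<\infty$, then also $\|f^z-Q\|_1\le\varepsilon+(\|f\|_1-M)_+$.*

*In particular, these conclusions hold at all times for every admissible solution with*
$$
\|(f_0-Q)_+\|_{9/7}\le\eta_0,\qquad H(f_0)\le H(Q)+\eta_0 .
$$

In (S) the stability is quantitative. Define
$$
\eta(f)=\frac{(H(f)-H(Q))_+}{K(Q)}+\frac{\delta(f)}{K(Q)^{1/3}},\qquad
\omega(\theta)=\int|\phi|\,\big[F(e,\ell)-F(e+\theta|\phi|,\ell)\big]\,dx\,dv .
$$
Along admissible solutions $\eta(f(t))\le\eta(f_0)$. We show below that $\omega(\theta)\to0$ as $\theta\downarrow0$.

**Theorem 4.** *In (S), let $f\geq0$, $K(f)<\infty$ and $\eta=\eta(f)\le1$. Put $\zeta=\eta^{1/2}$. If $m_Q(r)/r^\kappa$ is nonincreasing, one may instead take $\zeta=\min\{\eta^{1/2},(1+\kappa)\eta\}$. Then, with an absolute constant $C$,*
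$$
W(f-Q)\le CK(Q)\zeta,\qquad \|f-Q\|_Q\le4\omega(\theta)+CK(Q)\Big(\theta+\frac\zeta\theta\Big)\quad(0<\theta\le1).
$$
*If $Q$ is isotropic, then $K(|f-Q|)\le CK(Q)\eta^{1/2}$. If $Q$ is bounded with compact support, then $\|f-Q\|_Q\le C_Q\,\zeta^{1/2}$.*

### 1.5. What is new

Since $\|u\|_{9/7}\le\|u\|_1^{7/9}\|u\|_\infty^{2/9}$, Theorem 3 contains the stability theorems of [LMR1] and [LMR2]. It also contains the compactness theorem of [LMR1], without the hypothesis that the potentials are close to $\phi_Q$. The main gains are these.

1. Minimality and uniqueness are global, and the inequality is explicit and sharp.
2. The equilibrium may have jumps, plateaus, a central cusp, infinite extent and infinite mass. Section 6 treats three standard models that violate (R).
3. Perturbations need no $L^\infty$ bound.
4. Anisotropic models get a stability rate. For isotropic models under spherical perturbations, the constants are the same for all equilibria.

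The non-spherical part of Theorem 3 has no rate, so it does not replace the local estimate of [Le] under (R). We claim nothing about non-spherical perturbations of anisotropic models, where stability is not expected in general [LMR2].

The proof does not linearize. We cut $f$ and $Q$ into superlevel sets, as in multiple water-bag models, and match the radii of corresponding sets by monotone transport. The key step is the pointwise inequality (9) below. The use of transport to reveal hidden convexity is due to McCann [Mc]. Calvez, Carrillo and Hoffmann [CCH] used radial transport to show that critical points of Keller–Segel energies are global minimizers. Lemma 7 is a quantitative bathtub principle in the spirit of [Le]. Lemma 9 is a case of a theorem of Burchard and Guo [BG], and we include a proof.

## 2. Preliminaries

For a radial density with enclosed mass $m(r)$, Newton's theorem gives the potential $-\int_r^\infty m(s)s^{-2}ds$ and the energy
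$$
W=\frac12\int_0^\infty \frac{m(r)^2}{r^2}\,dr . \tag{3}
$$
Formula (3) also holds for differences of densities of finite energy. For a.e. $(m,r)$, the conditions $m<m_f(r)$ and $r>r_f(m)$ are equivalent. Hence
$$
W(\bar\rho_f)=\int_0^\infty\frac{m}{r_f(m)}\,dm . \tag{4}
$$
If $f\preceq Q$, then $\int f\le M$, so only $m<M$ contributes.

If $Q$ is isotropic, $\rho_Q$ is nonincreasing because $\phi$ is nondecreasing. Thus $\bar\rho_Q=\rho_Q$ in both settings. Since $W(Q)<\infty$, the function $m_Q$ is finite and continuous, with $m_Q(0)=0$. So $\phi\in C^1(0,\infty)$, $\phi<0$ and $\phi'=m_Q/r^2$. By monotonicity of $m_Q$ and Cauchy–Schwarz,
$$
m_Q(r)/r\le|\phi(r)|\le(2W(Q)/r)^{1/2}. \tag{5}
$$
For $0<m<M$ we have $0<r_Q(m)<\infty$ and $m_Q(r_Q(m))=m$. The map $r_Q$ carries Lebesgue measure on $(0,M)$ to $dm_Q$. We put
$$
L(r)=r\,m_Q(r),
$$
which is nondecreasing.

Let $E(\tau,\ell)=\sup\{e\in\mathbb Q:F(e,\ell)>\tau\}$, a Borel function. Level sets of $e$ are $\nu$-null. Hence, for a.e. $(\tau,\ell)$, the *layer* $\{Q>\tau\}$ in the fibre $\ell$ equals $\{e<E(\tau,\ell)\}$ up to a null set. To *sum over layers* means to integrate in $d\tau\,d\ell$ in (S), and in $d\tau$ in (I).

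**Lemma 5.** *We have $E<0$ a.e. In particular, $e<0$ a.e. on $\{Q>0\}$. Moreover, $\omega(\theta)\to0$ as $\theta\downarrow0$.*

*Proof.* It suffices to work in (S). Suppose that $E\ge0$ on a set of positive measure contained in $\{\ell\le\ell_1\}$. By (5), for large $\sigma$,
$$
m_Q(\sigma)\ge c\int_0^\sigma\big(2|\phi|-\ell_1/r^2\big)_+^{1/2}dr\ge c'\sqrt\sigma .
$$
By (3), this contradicts $W(Q)<\infty$.

Each $F(\cdot,\ell)$ has at most countably many jumps, so $F(e+\theta|\phi|,\ell)\uparrow Q$ a.e. as $\theta\downarrow0$. Since $\int|\phi|Q=2W(Q)<\infty$, dominated convergence gives $\omega(\theta)\to0$. ∎

## 3. Proof of Theorem 1

### 3.1. One layer

Fix $d\in\{1,3\}$, $\ell\ge0$ and $E<0$. Put
$$
a(r)=\big(2E-2\phi(r)-\ell/r^2\big)_+^{1/2},\qquad n_0(r)=\frac1d\,r^{d-1}a(r)^d,\qquad N_0(r)=\int_0^rn_0 .
$$
The derivative of $\phi+\ell/(2r^2)$ is $(L(r)-\ell)/r^3$. So this function is first nonincreasing and then nondecreasing, and it tends to $0$ at infinity. Therefore $\{a>0\}$ is empty or a bounded interval $(r_-,r_+)$. By (5), $a(r)=O(r^{-1/4})$, so $N_0(\infty)<\infty$.

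**Lemma 6.** *Let $\chi:(0,\infty)^2\to[0,1]$ be measurable, and put*
$$
n(s)=s^{d-1}\!\int_0^\infty\!\chi(s,p)\,p^{d-1}dp,\qquad
k(s)=s^{d-1}\!\int_0^\infty\!\Big(p^2+\frac{\ell}{s^2}\Big)\chi(s,p)\,p^{d-1}dp,\qquad N(s)=\int_0^sn .
$$
*If $N(\infty)\le N_0(\infty)$, then for every measurable $\lambda:(0,\infty)\to[0,\infty)$,*
$$
\int_0^\infty\lambda(\sigma)N(\sigma)\frac{d\sigma}{\sigma^3}\le\frac12\int_0^\infty k\,ds+\int_0^\infty\!\!\int_0^\infty\big(\lambda(\sigma)-L(r)\big)_+n_0(r)\,dr\,\frac{d\sigma}{\sigma^3}. \tag{6}
$$
*For $\chi=\mathbf 1_{\{p<a(s)\}}$ we have*
$$
\int_0^\infty k\,ds=\int_0^\infty\frac{L(s)}{s^2}\,n_0(s)\,ds . \tag{7}
$$

*Proof.* We may assume $N(\infty)>0$.

**Step 1: a pointwise inequality.** The set $J=\{0<N<N_0(\infty)\}$ is an interval $(\alpha,\beta)$, and $n=0$ a.e. outside $J$. The map $N_0$ is a $C^1$ diffeomorphism from $(r_-,r_+)$ onto $(0,N_0(\infty))$. Hence $R=N_0^{-1}\circ N$ is nondecreasing and locally absolutely continuous on $J$. It satisfies
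$$
n_0(R)R'=n\ \text{ a.e.},\qquad R(s)\to r_-\ \text{ as }s\downarrow\alpha .
$$
Define
$$
P(r)=r\,a(r),\qquad b(s)=\frac{P(R(s))}{s},\qquad G(s)=\frac{P(R(s))^{d+2}}{d(d+2)\,s^2}.
$$
On $(r_-,r_+)$ we have $P^2=2r^2(E-\phi)-\ell$, and so
$$
rPP'=P^2+\ell-L .
$$
Also $P^d=d\cdot r\,n_0$, so $P(R)^dR'=d\cdot R\,n$. The function $G$ is locally absolutely continuous on $J$, and these two identities give
$$
G'=n\Big(b^2+\frac{\ell-L(R)}{s^2}\Big)-\frac{2\,s^{d-1}b^{d+2}}{d(d+2)} . \tag{8}
$$
On the other hand, $0\le\chi\le1$ implies
$$
k-n\Big(b^2+\frac\ell{s^2}\Big)=s^{d-1}\!\int_0^\infty\!(p^2-b^2)\chi\,p^{d-1}dp\ \ge\ s^{d-1}\!\int_0^b(p^2-b^2)p^{d-1}dp=-\frac{2\,s^{d-1}b^{d+2}}{d(d+2)} .
$$
Comparing with (8), we obtain
$$
k\ \ge\ \frac{L(R)}{s^2}\,n+G'\qquad\text{a.e. on }J. \tag{9}
$$

If $\chi=\mathbf 1_{\{p<a(s)\}}$, then $R(s)=s$, $b=a$, and (9) is an equality. In that case $G$ is a multiple of $s^da^{d+2}$. This tends to $0$ at both ends of $(r_-,r_+)$; if $r_-=0$, use $a=O(s^{-1/4})$. Integration gives (7).

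**Step 2: integration.** It suffices to prove (6) when $\int k<\infty$ and $\chi$ vanishes for $s$ near $0$. Indeed, replacing $\chi$ by $\chi\mathbf 1_{\{s>s_0\}}$ preserves the hypothesis and decreases $k$, and $N$ is recovered monotonically as $s_0\downarrow0$.

Then $\alpha>0$. Since $P(r)\to0$ as $r\downarrow r_-$, we get $G(\alpha+)=0$. Since $G\ge0$, integrating (9) gives
$$
\frac12\int_0^\infty k\,ds\ \ge\ \frac12\int_J\frac{L(R)}{s^2}\,n\,ds=\int_0^\infty\!\!\int_{J\cap(0,\sigma)}L(R)\,n\,ds\,\frac{d\sigma}{\sigma^3}.
$$
Now use $\lambda\le L(R)+(\lambda-L(R))_+$ and the substitution $r=R(s)$. For each $\sigma$,
$$
\lambda(\sigma)N(\sigma)\le\int_{J\cap(0,\sigma)}L(R)\,n\,ds+\int_0^\infty\big(\lambda(\sigma)-L(r)\big)_+n_0(r)\,dr .
$$
Integrating against $d\sigma/\sigma^3$ proves (6). ∎

### 3.2. Summing the layers

We claim that every $f\preceq Q$ satisfies
$$
K(f)\ \ge\ \int_0^\infty\!\!\int_0^{m_f(\sigma)}m\,r_Q(m)\,dm\,\frac{d\sigma}{\sigma^3}\ =\ \frac12\int_0^M\frac{m\,r_Q(m)}{r_f(m)^2}\,dm . \tag{10}
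$$
The equality is Tonelli's theorem. For the inequality, we apply Lemma 6 to a.e. layer, with $E=E(\tau,\ell)$. Where the layer of $Q$ is null, so is that of $f$, and both are ignored.

*In (S)*, take $d=1$, $c_d=8\pi^2$ and
$$
\chi(s,p)=\tfrac12\big(\mathbf 1_{\{f(s,p,\ell)>\tau\}}+\mathbf 1_{\{f(s,-p,\ell)>\tau\}}\big).
$$

*In (I)*, take $d=3$, $\ell=0$ and $c_d=16\pi^2$. By monotone convergence in (10), we may assume that $f$ is bounded with compact support. Let $B$ be a centred ball containing the support of $\rho_f$. Ryff's theorem [BS, Ch. 2, §7] says that a nonnegative function on a finite nonatomic measure space is the composition of its decreasing rearrangement with a measure-preserving map. So there is a function $s(x)$ on $B$, with the same distribution as $|x|$, such that $\rho_f(x)=\rho_f^*(s(x))$ a.e. The image of Lebesgue measure on $\{f>\tau\}$ under $(x,v)\mapsto(s(x),|v|)$ is at most $c_d\,s^2p^2\,ds\,dp$. Let $\chi$ be its density with respect to that measure.

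In both settings $c_dN(\infty)=\mu_f\le\mu_Q=c_dN_0(\infty)$. Summing over layers turns
$$
c_dN(\sigma),\quad \frac{c_d}2\int k,\quad c_d\,n_0(r)\,dr\qquad\text{into}\qquad m_f(\sigma),\quad K(f),\quad dm_Q(r),
$$
respectively. Put $\Lambda(m)=m\,r_Q(m)=L(r_Q(m))$, extended to $m=0$ and $m=M$ by one-sided limits. Then (6) gives
$$
\int_0^\infty\lambda(\sigma)m_f(\sigma)\frac{d\sigma}{\sigma^3}\le K(f)+\int_0^\infty\!\!\int_0^M\big(\lambda(\sigma)-\Lambda(m)\big)_+dm\,\frac{d\sigma}{\sigma^3}.
$$

Choose $\lambda(\sigma)=\min\{j,\Lambda(m_f(\sigma))\}\mathbf 1_{\{\sigma>1/j\}}$. The last integral is finite, because $\Lambda(m)\to\infty$ as $m\to\infty$ when $M=\infty$. Since $\Lambda$ is nondecreasing, its integrand vanishes for $m>m_f(\sigma)$. Subtracting this integral, we get
$$
\int_{1/j}^\infty\int_0^{m_f(\sigma)}\min\{j,\Lambda(m)\}\,dm\,\frac{d\sigma}{\sigma^3}\le K(f).
$$
Letting $j\to\infty$ proves (10).

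### 3.3. Conclusion

Summing (7) over layers and using (4) gives
$$
2K(Q)=\int\frac{m_Q(r)}r\,dm_Q(r)=\int_0^M\frac m{r_Q}\,dm=W(Q).
$$
By (4), Cauchy–Schwarz and (10),
$$
W(\bar\rho_f)^2\le\int_0^M\frac{m\,r_Q}{r_f^2}\,dm\int_0^M\frac m{r_Q}\,dm\le4K(f)K(Q).
$$
Together with Riesz's inequality [LL, Thm 3.7], this proves (1). Since $H(Q)=-\frac12W(Q)$,
$$
K(f)-W(\bar\rho_f)-H(Q)\ \ge\ \int_0^Mm\Big(\frac{r_Q}{2r_f^2}-\frac1{r_f}+\frac1{2r_Q}\Big)dm .
$$
This is (2).

The function $f=Q(\gamma x,v/\gamma)$ has $\mu_f=\mu_Q$, $r_f=r_Q/\gamma$, $K(f)=\gamma^2K(Q)$ and $W(f)=2\gamma K(Q)$. So (1) is an equality, and both sides of (2) equal $(\gamma-1)^2K(Q)$. ∎

## 4. Coercivity and uniqueness

Let $f\preceq Q$ with $K(f)<\infty$. Then $\int|\phi|f=2W(Q,f)<\infty$ by (1). Expanding $W$ around $Q$ gives
$$
\mathcal E(f):=\int e\,(f-Q)=H(f)-H(Q)+W(f-Q). \tag{11}
$$

**Lemma 7.** *For such $f$, every measurable $w\ge0$ with $wQ\in L^1$, and every $\theta>0$,*
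$$
\int w\,(Q-f)_+\le\int w\,\big[F(e,\ell)-F(e+\theta w,\ell)\big]+\frac{\mathcal E(f)}\theta . \tag{12}
$$
*Consequently,*
$$
\|f-Q\|_Q\le4\omega(\theta)+\Big(1+\frac4\theta\Big)\mathcal E(f)+4\sqrt{W(Q)\,W(f-Q)} . \tag{13}
$$

*Proof.* In a fibre, let $A=\{f>\tau\}$ and $A_0=\{Q>\tau\}$. For a.e. layer, $\nu(A)\le\nu(A_0)<\infty$. If $\nu(A_0)>0$, then $-\infty<E<0$, and
$$
\int_Ae\,d\nu-\int_{A_0}e\,d\nu=\int_{A\triangle A_0}|e-E|\,d\nu+|E|\big(\nu(A_0)-\nu(A)\big)\ \ge\ \int_{A_0\setminus A}(E-e)\,d\nu .
$$
A point with $f\le\tau<F(e+\theta w,\ell)$ lies in $A_0\setminus A$ and satisfies $E-e\ge\theta w$. Summing over layers therefore gives
$$
\mathcal E(f)\ge\theta\int w\,\big(F(e+\theta w,\ell)-f\big)_+,
$$
which implies (12).

The weight in $\|\cdot\|_Q$ is $e+2|\phi|$. It is at most $2|\phi|$ on $\{Q>0\}$, by Lemma 5. From $|f-Q|=2(Q-f)_++(f-Q)$ we get
$$
\|f-Q\|_Q\le4\int|\phi|(Q-f)_++\mathcal E(f)+4W(Q,f-Q).
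$$
Now apply (12) with $w=|\phi|$, and Cauchy–Schwarz. ∎

**Proof of Corollary 2(b).** We use (3), the inequality $(m_f-m_Q)^2\le|m_f^2-m_Q^2|$, Tonelli, Cauchy–Schwarz and (2):
$$
W(\bar\rho_f-\rho_Q)\le\int_0^Mm\Big|\frac1{r_f}-\frac1{r_Q}\Big|\,dm\le\sqrt{2\Delta\,W(Q)}=2\sqrt{K(Q)\Delta}.
$$

For the second bound, note that for each $m$,
$$
\frac{r_Q}2\Big(\frac1{r_f}-\frac1{r_Q}\Big)^2=\bigg|\int_{r_f}^{r_Q}\Big|\frac{r_Q}r-1\Big|\frac{dr}{r^2}\bigg| .
$$
By (2) and Tonelli,
$$
\Delta\ge\int_0^\infty\bigg|\int_{m_Q(r)}^{m_f(r)}m\,\Big|\frac{r_Q(m)}r-1\Big|\,dm\bigg|\,\frac{dr}{r^2}.
$$
Suppose that $m_Q/r^\kappa$ is nonincreasing. Then $m_Q(r)>0$ for all $r>0$. Write $m=y\,m_Q(r)$. The hypothesis gives $r_Q(m)/r\ge y^{1/\kappa}$ if $y>1$, and $r_Q(m)/r\le y^{1/\kappa}$ if $y<1$. So, with $Y=m_f(r)/m_Q(r)$, the inner term is at least $m_Q(r)^2$ times
$$
\int_1^Yy\,(y^{1/\kappa}-1)\,dy=\frac{(Y-1)^2+2Y\big[\kappa Y^{1+1/\kappa}-(\kappa+1)Y+1\big]}{2(2\kappa+1)} .
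$$
The square bracket is nonnegative by convexity. By (3), $\Delta\ge W(\bar\rho_f-\rho_Q)/(2\kappa+1)$.

**Proof of (a).** By (2), $\Delta\ge0$. Suppose that $\Delta=0$. Then $\bar\rho_f=\rho_Q$ by (b), and $W(f)=W(\bar\rho_f)$ by (2). In (I) we use Lieb's strict rearrangement inequality [LL, Thm 3.9]: if $W(\rho)=W(\rho^*)<\infty$, then $\rho$ is a translate of $\rho^*$. So, after a translation in (I), $\rho_f=\rho_Q$. Then $\mathcal E(f)=0$ by (11), and (13) with $\theta\to0$ gives $f=Q$.

If two monotone equilibria have the same $\mu$, each has energy at most that of the other. By the equality case they coincide, since both are centred at the origin.

**Proof of (c).** Since $\rho_Q$ is nonincreasing, (b) applies with $\kappa=3$. This gives $W(f-Q)\le7\Delta$, and so $\mathcal E(f)\le8\Delta$.

Take $w=|v|^2/2$ in (12). Then $F(e+\theta w)=Q(x,\sqrt{1+\theta}\,v)$, which has kinetic energy $(1+\theta)^{-5/2}K(Q)\ge(1-\frac52\theta)K(Q)$. Hence
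$$
K((Q-f)_+)\le\inf_{\theta>0}\Big(\frac52\theta K(Q)+\frac{8\Delta}\theta\Big)=\sqrt{80K(Q)\Delta}.
$$
By (1), $(\sqrt{K(f)}-\sqrt{K(Q)})^2\le\Delta$, so $K(f)-K(Q)\le2\sqrt{K(Q)\Delta}+\Delta$. Finally,
$$
K(|f-Q|)=2K((Q-f)_+)+K(f)-K(Q),
$$
and $2\sqrt{80}+2<20$. ∎

## 5. Stability

In this section $q=9/7$, and $C$ denotes absolute constants.

### 5.1. Removing the excess

**Lemma 8.**

(i) *If $f\preceq f_0$, then $\delta(f)\le\delta(f_0)\le\|(f_0-Q)_+\|_q$.*

(ii) *If $K(f)$ and $\delta(f)$ are finite, then $W(f)<\infty$. If moreover $\eta(f)\le1$, then $f=g+h$ with $g,h\ge0$, $g\preceq Q$ and*
$$
\big[H(g)-H(Q)\big]+K(h)+W(h)\le CK(Q)\eta(f),\qquad \|h\|_Q\le CK(Q)\eta(f)^{1/2}. \tag{14}
$$

*Proof.* (i) The first inequality holds because $f^\sharp\le f_0^\sharp$. For the second, use the identity
$$
(y-y')_+^q=q(q-1)\iint_{0<\tau'<\tau}(\tau-\tau')^{q-2}\,\mathbf 1_{\{y>\tau,\ y'\le\tau'\}}\,d\tau\,d\tau'\qquad(y,y'\ge0).
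$$
On a.e. fibre,
$$
|\{f_0^\sharp>\tau,\ Q^\sharp\le\tau'\}|=\big(\mu_{f_0}(\tau)-\mu_Q(\tau')\big)_+\le\nu\{f_0>\tau,\ Q\le\tau'\}.
$$
Integrating proves (i).

(ii) Write $\delta=\delta(f)$. Since $\delta$ and $\mu_Q$ are finite, the sets $\{f>\tau\}$, $\tau>0$, have finite measure on a.e. fibre. On $\{f>0\}$ define Ryff's map
$$
V(x,v)=\nu\{f>f(x,v)\}+\nu\{(x',v'):f(x',v')=f(x,v),\ |x'|<|x|\},
$$
computed in the fibre through $(x,v)$. It is measurable by Fubini. The sets $\{|x|=\text{const}\}$ are $\nu$-null, so the second term is uniformly distributed on each level set of $f$ of positive measure. Thus, on a.e. fibre, $V$ carries $\nu|_{\{f>0\}}$ to Lebesgue measure on $(0,\nu\{f>0\})$, and $f=f^\sharp(V)$ a.e. on $\{f>0\}$.

Put $g=\min\{f,Q^\sharp(V)\}$ on $\{f>0\}$ and $g=0$ elsewhere. Put $h=f-g$. Then $g\preceq Q$ and $\|h\|_q=\delta$.

For every $U>0$, splitting the velocity integral at $|v|=U$ gives
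$$
\rho_h(x)\le CU^{2/3}\|h(x,\cdot)\|_q+U^{-2}\int|v|^2h\,dv .
$$
Optimizing in $U$ and using Hölder's inequality, we get $\|\rho_h\|_{6/5}\le C\delta^{3/4}K(h)^{1/4}$. By the Hardy–Littlewood–Sobolev inequality,
$$
W(h)\le C\delta^{3/2}K(h)^{1/2}\le\tfrac14K(h)+C\delta^3 . \tag{15}
$$
Together with (1) for $g$, this gives $W(f)<\infty$.

Let $\Delta=H(g)-H(Q)\ge0$. By (1), $W(g)\le\frac12K(g)+2K(Q)$. Also $K(g)=\Delta-K(Q)+W(g)$. Hence $W(g)\le3K(Q)+\Delta$. By Cauchy–Schwarz and Young's inequality,
$$
2W(g,h)\le CW(g)^{1/2}\delta^{3/4}K(h)^{1/4}\le\tfrac14K(h)+\tfrac12\Delta+C\big(K(Q)^{2/3}\delta+\delta^3\big).
$$
Therefore
$$
H(f)-H(Q)=\Delta+K(h)-W(h)-2W(g,h)\ \ge\ \tfrac12\big(\Delta+K(h)\big)-C\big(K(Q)^{2/3}\delta+\delta^3\big).
$$
If $\eta(f)\le1$, then $\delta^3\le K(Q)^{2/3}\delta\le K(Q)\eta(f)$. With (15), this gives the first bound in (14). The second follows from $\|h\|_Q\le K(h)+2\sqrt{W(Q)W(h)}$. ∎

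### 5.2. Proof of Theorem 4

Write $f=g+h$ as in Lemma 8, and note that $\eta\le\zeta\le1$. Corollary 2(b), (11) and (14) give
$$
W(g-Q)+\mathcal E(g)+W(h)\le CK(Q)\zeta .
$$
The bound on $W(f-Q)$ follows. The bound on $\|f-Q\|_Q$ follows from (13) applied to $g$, from (14), and from $\zeta^{1/2}\le\theta+\zeta/\theta$. For isotropic $Q$, use $K(|f-Q|)\le K(|g-Q|)+K(h)$ and Corollary 2(c).

Now let $Q$ be bounded with compact support. It suffices to show that $\omega(\theta)\le C_Q\theta$, and then to optimize in $\theta$. Use the notation of §3.1 with $d=1$ and $\ell>0$; then $r_->0$ by (5). Since $a-(a^2-y)_+^{1/2}\le y/a$ for $y\geq0$,
$$
\omega(\theta)=8\pi^2\iiint|\phi|\Big(a-\big(a^2-2\theta|\phi|\big)_+^{1/2}\Big)dr\,d\tau\,d\ell\le16\pi^2\theta\,\|\phi\|_\infty^2\iint\int_{r_-}^{r_+}\frac{dr}a\,d\tau\,d\ell .
$$

As a function of $\xi=1/r$, the potential $\phi$ is convex, since its derivative is $-m_Q(1/\xi)$. Hence
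$$
a^2-\ell\,(r_-^{-1}-\xi)(\xi-r_+^{-1})
$$
is concave in $\xi$ on $[r_+^{-1},r_-^{-1}]$. It vanishes at both endpoints, so it is nonnegative (compare [LMR1, Lemma 2.1]). It follows that
$$
\int_{r_-}^{r_+}\frac{dr}a\le\frac{\pi r_+^2}{\sqrt\ell}.
$$
The quantities $\tau$, $\ell$ and $r_+$ are essentially bounded over the nonempty layers. Thus $\omega(\theta)\le C_Q\theta$. ∎

### 5.3. Translations

**Lemma 9** (cf. [BG]). *In (I), let $\rho_n\ge0$ satisfy $W(\rho_n^*)<\infty$, $W(\rho_n^*-\rho_Q)\to0$ and $W(\rho_n^*)-W(\rho_n)\to0$. Then, along a subsequence, $W(\rho_n(\cdot+z_n)-\rho_Q)\to0$ for some $z_n\in\mathbb R^3$.*

*Proof.* Recall that $W^{1/2}$ is a multiple of the $\dot H^{-1}$ norm. Let $m_n$ be the enclosed mass of $\rho_n^*$. By (3) and monotonicity, $m_n\to m_Q$ pointwise. These functions are concave in $r^3$, so their derivatives converge a.e. That is, $\rho_n^*\to\rho_Q$ a.e.

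**Truncation.** Let $T_j(y)=\min\{(y-1/j)_+,j\}$ and $u_n^j=T_j(\rho_n)$. Both $T_j$ and $\mathrm{id}-T_j$ are continuous and nondecreasing, so they commute with rearrangement. Since $W(\rho_n^*)$ is bounded, $(u_n^j)^*$ is supported in a centred ball whose diameter $D_j$ does not depend on $n$. By bounded convergence, $(u_n^j)^*\to T_j(\rho_Q)$ in $L^1\cap L^{6/5}$, hence in $\dot H^{-1}$. Riesz's inequality then gives
$$
\limsup_{n\to\infty}W(\rho_n-u_n^j)\le W\big(\rho_Q-T_j(\rho_Q)\big). \tag{16}
$$
The right side tends to $0$ as $j\to\infty$, by dominated convergence.

**Tightness.** Expand $W(\rho_n)$ using $\rho_n=u_n^j+(\rho_n-u_n^j)$, and apply Riesz's inequality to each term. This gives
$$
W((u_n^j)^*)-W(u_n^j)\le W(\rho_n^*)-W(\rho_n)\to0 .
$$
Split the kernel as
$$
|x|^{-1}=D_j^{-1}+(|x|^{-1}-D_j^{-1})_+-(D_j^{-1}-|x|^{-1})_+ .
$$
The constant term contributes equally for $u_n^j$ and $(u_n^j)^*$. Riesz's inequality applies to the second term. The third term contributes nothing for $(u_n^j)^*$. Hence its contribution for $u_n^j$ tends to $0$, and so
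$$
\iint_{|x-y|>2D_j}u_n^j(x)\,u_n^j(y)\,dx\,dy\to0 . \tag{17}
$$

Fix $i$ with $T_i(\rho_Q)\ne0$, so that $\int u_n^i$ has a positive limit. Averaging (17) in $x$, we find $z_n$ with $\int_{|y-z_n|>2D_i}u_n^i\to0$. Translate so that $z_n=0$. For $j\ge i$ we have $u_n^j\ge u_n^i$, so (17) gives
$$
\int_{|x|>2D_i+2D_j}u_n^j\to0 .
$$
Thus, up to an error that tends to $0$ in $L^{6/5}$, the sequence $(u_n^j)_n$ is uniformly bounded and supported in a fixed ball. By Rellich's theorem and duality, it is precompact in $\dot H^{-1}$. By (16), so is $(\rho_n)$.

**The limit.** We have $\int_\Omega\rho_n\le m_n(r)$ whenever $|\Omega|\le\frac{4\pi}3r^3$. So $(\rho_n)$ is locally uniformly integrable. A subsequence therefore converges to some $\rho\ge0$, weakly in $L^1_{\rm loc}$ and strongly in $\dot H^{-1}$. The limit satisfies $\int_{|x|<r}\rho^*\le m_Q(r)$ for all $r$. By (3),
$$
W(\rho_Q)=\lim W(\rho_n)=W(\rho)\le W(\rho^*)\le W(\rho_Q).
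$$
Hence $\rho^*=\rho_Q$. By Lieb's strict inequality, $\rho$ is a translate of $\rho_Q$. ∎

### 5.4. Proof of Theorem 3

In (S), the first assertion follows from Theorem 4 and Lemma 5.

In (I), suppose that it fails along a sequence with $\eta(f_n)\to0$. Write $f_n=g_n+h_n$ as in Lemma 8, so that $H(g_n)\to H(Q)$. By (2) and Corollary 2(b), Lemma 9 applies to $\rho_{g_n}$. After translating and passing to a subsequence, $W(g_n-Q)\to0$. Then (11), (13) and Lemma 5 give $\|g_n-Q\|_Q\to0$.

Since $K$ and $W$ are translation invariant, $K(h_n)+W(h_n)\to0$ still holds, and so $\|h_n\|_Q\to0$. Thus $\|f_n-Q\|_Q+W(f_n-Q)\to0$ for the translated sequence. This is a contradiction.

If $M<\infty$, then for every $r>0$,
$$
\|f^z-Q\|_1=2\int(Q-f^z)_++\|f\|_1-M\le2\big(M-m_Q(r)\big)+\frac{2\|f^z-Q\|_Q}{|\phi(r)|}+\|f\|_1-M .
$$
Choose $r$ large and then $\eta_0$ small to get the $L^1$ bound. The statement about solutions follows from Lemma 8(i). ∎

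## 6. Three cuspy models

Let $\rho$ be a radial density of finite energy with potential $-\Psi$. Suppose that $\rho=\Gamma(\Psi)$, where $\Gamma(0)=\Gamma'(0)=0$ and $\Gamma''$ is nonnegative and nondecreasing. Define $F$ by Eddington's formula [BT]:
$$
F(e)=\frac1{\sqrt8\,\pi^2}\int_0^{-e}\Gamma''(-e-u)\,\frac{du}{\sqrt u}\qquad(-\sup\Psi<e<0).
$$
Put $F=0$ for $e\ge0$ and $F=\infty$ for $e\le-\sup\Psi$. Then $F$ is nonincreasing, and Tonelli's theorem gives
$$
\int F\big(\tfrac12|v|^2-\Psi\big)\,dv=\int_0^\Psi\Gamma''(u)(\Psi-u)\,du=\rho .
$$
So $Q=F(e)$ is an isotropic monotone equilibrium. We check the condition on $\Gamma$ for three standard models [BT]. Each has finite energy by (3).

* **Hernquist.** Here $\rho=[2\pi r(1+r)^3]^{-1}$ and $\Psi=(1+r)^{-1}$. Thus $2\pi\Gamma=\Psi^4/(1-\Psi)$, a power series with nonnegative coefficients.

* **Jaffe.** Here $\rho=[4\pi r^2(1+r)^2]^{-1}$ and $\Psi=\log(1+1/r)$. Thus $\pi\Gamma=4\sinh^4(\Psi/2)$, again such a power series.

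* **Navarro–Frenk–White.** Here $\rho=[4\pi r(1+r)^2]^{-1}$ and $\Psi=\log(1+r)/r$. With $y=r/(1+r)$, the enclosed mass is $m=\sum_{k\ge2}y^k/k$, so $X=y^2/m$ decreases with $r$. Using $d\Psi/dr=-m/r^2$, we find
$$
4\pi\Gamma'=\frac{1+3r}{(1+r)^3m},\qquad 4\pi\Gamma''=\Big(\frac1y-1\Big)X^2\Big[6+\Big(\frac1y+2\Big)\frac Xy\Big].
$$
Hence $\Gamma'\to0$ as $r\to\infty$. Also $\Gamma''$ is positive and decreasing in $r$, so it is increasing in $\Psi$.

All three models have unbounded density and infinite extent. The Jaffe potential is unbounded, and the Navarro–Frenk–White mass is infinite. By Corollary 2, each is the unique minimizer of the energy among its rearrangements, up to translation. By Theorem 3, each is orbitally stable under perturbations without any symmetry.

## References

[Al] J.-J. Aly, On the lowest energy state of a collisionless self-gravitating system under phase volume constraints, *MNRAS* 241 (1989), 15.

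[An] V. A. Antonov, Remarks on the problem of stability in stellar dynamics, *Soviet Astron.* 4 (1961), 859–867.

[BG] A. Burchard, Y. Guo, Compactness via symmetrization, *J. Funct. Anal.* 214 (2004), 40–73.

[BS] C. Bennett, R. Sharpley, *Interpolation of Operators*, Academic Press, 1988.

[BT] J. Binney, S. Tremaine, *Galactic Dynamics*, 2nd ed., Princeton University Press, 2008.

[CCH] V. Calvez, J. A. Carrillo, F. Hoffmann, Uniqueness of stationary states for singular Keller–Segel type models, arXiv:1905.07788.

[DBF] J. P. Doremus, G. Baumann, M. R. Feix, Stability of a self gravitating system with phase space density function of energy and angular momentum, *Astron. Astrophys.* 29 (1973), 401.

[GR] Y. Guo, G. Rein, Isotropic steady states in galactic dynamics, *Comm. Math. Phys.* 219 (2001), 607–629.

[Ia] M. Iacobelli, On the local uniqueness of steady states for the Vlasov–Poisson system, arXiv:1701.00262.

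[Le] M. Lemou, Extended rearrangement inequalities and applications to some quantitative stability results, *Comm. Math. Phys.* 348 (2016); arXiv:1509.08287.

[LL] E. H. Lieb, M. Loss, *Analysis*, 2nd ed., American Mathematical Society, 2001.

[LMR1] M. Lemou, F. Méhats, P. Raphaël, A new variational approach to the stability of gravitational systems, *Comm. Math. Phys.* 302 (2011); arXiv:0904.2443.

[LMR2] M. Lemou, F. Méhats, P. Raphaël, Orbital stability of spherical galactic models, *Invent. Math.* 187 (2012), 145–194.

[LP] P.-L. Lions, B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov–Poisson system, *Invent. Math.* 105 (1991), 415–430.

[Mc] R. J. McCann, A convexity principle for interacting gases, *Adv. Math.* 128 (1997), 153–179.

[Mo] C. Mouhot, Stabilité orbitale pour le système de Vlasov–Poisson gravitationnel, Séminaire Bourbaki, exp. 1044, *Astérisque* 352 (2013), 35–82.

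[Pf] K. Pfaffelmoser, Global classical solutions of the Vlasov–Poisson system in three dimensions for general initial data, *J. Differential Equations* 95 (1992), 281–303.

[Wo] G. Wolansky, On nonlinear stability of polytropic galaxies, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 16 (1999), 15–48.

[WZS] H. Wiechen, H. J. Ziegler, K. Schindler, Relaxation of collisionless self-gravitating matter: the lowest energy state, *MNRAS* (1988), 623–646.
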